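# Linear representations of mapping class groups and $\mathrm{Aut}(F_n)$ are controlled by subgroups of bounded complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local-to-global theorems for linear representations of arbitrary dimension. A representation of a finite-index subgroup of a mapping class group has finite image as soon as the elements supported on subsurfaces of Euler characteristic at least $-2$ act with finite order. Unitarity, integrality and rigidity are detected on the same subsurfaces. We also show that unipotence of the Torelli group can be checked in genus 2, and that boundedness of a complex representation of $\mathrm{Aut}(F_n)$ can be checked on free factors of bounded rank.

## 1 Introduction

Let $\mathrm{Mod}_{g,n}$ be the pure mapping class group of a genus $g$ surface with $n$ marked points, where $2g-2+n>0$. The *Torelli group* $\mathcal I_g\subset\mathrm{Mod}_g$ is the kernel of the action on homology, and $\mathrm{IA}_n\subset\mathrm{Aut}(F_n)$ is its analogue for a free group.

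Subgroups of these groups are often controlled by pieces whose size does not grow with $g$ or $n$. For instance, Day–Putman [DP] proved that $H_2(\mathrm{IA}_n)$ is spanned by the $\mathrm{GL}_n(\mathbb Z)$-orbits of relators in at most six letters. They deduced that the second rational homology of the level $\ell$ congruence subgroup vanishes for $n\ge 6$.

Results of this kind concern the homology of particular subgroups. We prove such a principle for all finite-index subgroups and for nonabelian invariants, namely linear representations. Most of what is known about these representations requires the dimension to be small compared with $g$ or $n$; see [Br, Kor, LL, PR]. None of our theorems restricts the dimension.

**Small subsurfaces.** Call a compact connected subsurface with nonempty boundary *small* if, after its marked points are deleted, its Euler characteristic is at least $-2$. The largest examples are four-holed spheres and two-holed tori. A mapping class is *small* if it is supported on a small subsurface.

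Let $K$ be a local field of any characteristic. A matrix in $\mathrm{GL}_N(K)$ is *neutral* if all its eigenvalues have absolute value 1.

**Theorem A (Eigenvalues are controlled locally).** *Let $\Gamma\subset\mathrm{Mod}_{g,n}$ have finite index and let $\rho\colon\Gamma\to\mathrm{GL}_N(K)$ be a representation. If $\rho(\gamma)$ is neutral for all small $\gamma\in\Gamma$, then $\rho(\gamma)$ is neutral for all $\gamma\in\Gamma$.*

Varying $K$ gives the following.

**Corollary B (Finiteness, unitarity, integrality, rigidity).** *Let $\Gamma\subset\mathrm{Mod}_{g,n}$ have finite index.*

1. *A representation of $\Gamma$ over any field has finite image if all small elements act with finite order.*
2. *A semisimple complex representation is unitarizable if all small elements act neutrally.*
3. *For a representation over a number field, all traces are algebraic integers if the traces of all small elements are.*
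4. *In a family of complex representations parametrized by an irreducible algebraic curve, all traces are constant if the traces of all small elements are.*

*Remark.* Dehn twists alone do not suffice: there are quantum representations with infinite image in which all Dehn twists have finite order [Fun]. Planar subsurfaces do not suffice either, since mapping classes supported on them act unipotently on homology.

*Remark.* Applying Theorem A to characters $\Gamma\to\mathbb R_{>0}$ shows that small elements span $H_1(\Gamma;\mathbb Q)$. This abelian case is close to the theorem of Boggi–Putman–Salter [BPS] that the rational homology of a finite cover of a surface is spanned by curves lying over pairs of pants.

**The Torelli group.** In the known representations of low dimension, the Torelli group acts unipotently. Our next theorem says that in every dimension this property is decided in genus 2.

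Choose disjoint separating curves $\gamma_1,\dots,\gamma_{g-1}$ that cut a closed genus $g$ surface into a row of genus 1 pieces $P_1,\dots,P_g$. Here $\gamma_i$ lies between $P_i$ and $P_{i+1}$. Set $X_i=P_i\cup P_{i+1}$.

**Theorem C (Unipotence of Torelli is controlled locally).** *Let $g\ge3$ and let $\rho\colon\mathrm{Mod}_g\to\mathrm{GL}_N(\mathbb C)$ be a representation. If every element of $\mathcal I_g$ supported on one of the $X_i$ acts unipotently, then every element of $\mathcal I_g$ acts unipotently.*

**Automorphisms of free groups.** The proofs of Theorems A and C use the complex structure of moduli space, which has no counterpart for $\mathrm{Aut}(F_n)$. A different argument gives an archimedean theorem there. A *Hadamard manifold* is a complete simply connected Riemannian manifold of nonpositive curvature.

**Theorem D (Fixed points are controlled locally).** *There is an absolute constant $k$ with the following property. Let $n\ge k$ and let a finite-index subgroup $\Gamma\subset\mathrm{Aut}(F_n)$ act by isometries on a Hadamard manifold. If the intersection of $\Gamma$ with each conjugate of $\mathrm{Aut}(F_k)$ has a fixed point, then $\Gamma$ has a fixed point.*

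In particular, a complex representation of $\Gamma$ is unitarizable if its restrictions to these subgroups are. A representation into $\mathrm{GL}_N(\mathbb Z)$ has finite image if these restrictions do.

*Remark.* For free groups our results fall short of those for surfaces. We do not prove a nonarchimedean version of Theorem D, nor an analogue of Theorem C for $\mathrm{IA}_n$.

**Earlier work.** Lasell–Ramachandran [LR] compared the monodromy of a representation on a reducible curve with its monodromy on the components, using harmonic maps. When Dehn twists act with finite order, the semisimple case of Corollary B(1) is closely related to two known facts. These are the existence of Shafarevich morphisms [Ey] and the numerical generation of curves in $\overline{\mathcal M}_{g,n}$ by one-dimensional strata (see [GKM]). Our argument needs no hypothesis of finite order and treats one absolute value at a time.

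The use of weights to control the Torelli group goes back to Hain [Ha]. Theorem D is a nonlinear version of the counting arguments of Knabe [Kn] and Kaluba–Kielak–Nowak [KKN], in the spirit of [IN].

**Sketch of proof.** The proof of Theorem A has three steps.

*Step 1. We reduce to pure braid groups.* Every curve is a simply branched cover of the sphere. An annulus containing two branch points lifts to a union of small subsurfaces.

*Step 2. We move one point at a time.* The representation gives a pluriharmonic map from a cover of configuration space to a symmetric space or building. Fixing all points but one gives a family of Riemann surfaces, and the energy of the map is the same on all of them.

*Step 3. We degenerate.* When the fixed points are spread far apart, these surfaces break into pairs of pants with neutral monodromy, and the energy tends to 0. So the energy vanishes in every coordinate direction, and the map is constant.

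**Outline.** In §2 we collect what we need about neutral groups and pluriharmonic maps. Steps 2 and 3 are in §3. Step 1 and Corollary B are in §4. Theorems C and D are proved in §5 and §6.

## 2 Tools for the proof

We may assume that $K=\mathbb C$ or that $K$ is nonarchimedean. A matrix is neutral if and only if some nonzero power of it is. A product of commuting neutral matrices is neutral.

### 2.1 Groups of neutral matrices

**Lemma 2.1.** *Let $H\subset\mathrm{GL}_N(K)$ be a finitely generated group of neutral matrices.*

1. *If $K$ is nonarchimedean, or if $H$ is absolutely irreducible, then $H$ is bounded.*
2. *If $K=\mathbb C$, there is a Lipschitz path $y\colon[0,\infty)\to\mathrm{GL}_N(\mathbb C)/\mathrm U(N)$ with $d(y(s),h\,y(s))=O(e^{-s})$ for each $h\in H$.*

*Proof.* Traces are bounded on $H$. If $H$ is absolutely irreducible, it spans the matrix algebra by Burnside's theorem. The trace form is nondegenerate, so $H$ is bounded.

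In general, extend $K$ and put $H$ in block upper triangular form with absolutely irreducible diagonal blocks. These blocks are bounded, so we may take them to be integral, respectively unitary. In the nonarchimedean case, conjugation by a suitable block scalar matrix makes a finite symmetric generating set integral.

In the complex case, let $a_s$ act by $e^{js}$ on the $j$th block. Then $a_sha_s^{-1}$ is within $O(e^{-s})$ of a unitary matrix, so we can take $y(s)=a_s^{-1}\mathrm U(N)$. ∎

### 2.2 Pluriharmonic maps

Let $S$ be a smooth connected quasiprojective variety and let $\sigma\colon\pi_1(S)\to\mathrm{GL}_N(K)$ be a representation. We consider two situations.

- $K=\mathbb C$, the representation $\sigma$ is semisimple, and $Y=\mathrm{GL}_N(\mathbb C)/\mathrm U(N)$.
- $K$ is nonarchimedean, the Zariski closure $G$ of the image is connected reductive, and $Y$ is the enlarged Bruhat–Tits building of $G$.

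In both cases $Y$ is a complete CAT(0) space. A subgroup of $\pi_1(S)$ fixes a point of $Y$ exactly when its image is bounded. We regard equivariant maps $\widetilde S\to Y$ as sections of a flat $Y$-bundle over $S$.

**Theorem 2.2 (Mochizuki; Brotbek–Daskalopoulos–Deng–Mese; Deng–Mese).** *There is a locally Lipschitz section $u$ with the following properties.*

1. *The restriction of $u$ to any smooth algebraic curve in $S$ is harmonic. It has finite energy if the loops around the punctures of the curve have neutral images.*
2. *Off a closed set of Hausdorff codimension at least 2, the section $u$ is smooth, and the Hermitian part of the pulled-back metric is a closed semipositive $(1,1)$-form $\omega$.*
3. *Let $t_0,\dots,t_r$ be coordinates at a smooth point of the boundary of a normal crossings compactification, with boundary $\{t_0=0\}$. Near this point, the derivatives of $u$ with respect to $\log t_0,t_1,\dots,t_r$ are bounded.*

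For $K=\mathbb C$, the section is the tame pure imaginary pluriharmonic metric of [Mo, Part 5]. The form $\omega$ is a multiple of $i\,\mathrm{tr}(\theta\wedge\theta^*)$, where $\theta$ is the Higgs field. Properties 1 and 3 are Simpson's estimates for $\theta$ [Si], in the form given in [Mo]. Neutral monodromy corresponds to a nilpotent residue.

For nonarchimedean $K$, the section is given by [BDDM, Theorem A] and [DM, Theorem A]. Property 1 is logarithmic energy growth with translation length 0. Property 2 is Gromov–Schoen regularity [GS, Theorem 6.4] together with pluriharmonicity. Property 3 holds because $\partial u$ is a multivalued logarithmic 1-form [DM, Theorem C].

We normalize $\omega$ so that its restriction to a curve is the energy density. It is locally bounded and the exceptional set has codimension 2, so $\omega$ is closed as a current on all of $S$.

## 3 Pure braid groups

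Let $\mathrm{Conf}_m\subset\mathbb C^m$ be the space of $m$ distinct ordered points. Its fundamental group $\mathrm{PB}_m$ is the group of compactly supported pure mapping classes of the plane with $m$ marked points. Call a braid *annular* if it is supported on an embedded annulus containing at most two marked points. Conjugates of annular braids are annular.

**Theorem 3.1.** *Let $\Lambda\subset\mathrm{PB}_m$ have finite index and let $\sigma\colon\Lambda\to\mathrm{GL}_N(K)$ be a representation. If $\sigma$ is neutral on the annular elements of $\Lambda$, then it is neutral on $\Lambda$.*

*Proof.* For $m\le2$ every braid is annular, so assume $m\ge3$. After extending $K$ and passing to composition factors, we may assume that $\sigma$ is absolutely irreducible. The identity component of its Zariski closure is then reductive. Replacing $\Lambda$ by a normal subgroup of finite index puts us in one of the situations of §2.2.

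Let $S\to\mathrm{Conf}_m$ be the finite cover with group $\Lambda$, and let $u$ and $\omega$ be as in Theorem 2.2. It is enough to prove that $u$ is constant, since then $\sigma(\Lambda)$ is bounded.

Fix $1\le i\le m$ and let $\pi\colon S\to\mathrm{Conf}_{m-1}$ forget the point $z_i$. The fiber $C_b$ over a configuration $b$ is a finite, possibly disconnected, cover of $\mathbb C\setminus b$. A loop around a puncture of $C_b$ is an annular braid. Hence the energy $e(b)$ of $u|_{C_b}$ is finite. We will prove that it is 0.

**Claim 1.** *The function $e$ is almost everywhere equal to a constant $c$.*

*Proof of claim.* Work over a small ball $U$ that is relatively compact in $\mathrm{Conf}_{m-1}$. Each end of $C_b$ is a half-infinite cylinder with coordinate $\zeta=\tau+\sqrt{-1}\,\vartheta$, equal to $-\log(z_i-z_j)$ or $\log z_i$. By Theorem 2.2(3), the derivatives of $u$ in the coordinates $(\zeta,b)$ are bounded on the ends over $U$.

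For large $T$, choose a smooth function $\chi_T$ that equals 1 away from the ends and depends only on $\tau$ on them. We require that $\chi_T=1$ for $\tau\le T$, that $\chi_T=0$ for $\tau\ge2T$, and that $|\partial_\tau\chi_T|\le2/T$. Set
$$e_T(b)=\int_{C_b}\chi_T\,\omega .$$
Then $e_T(b)\to e(b)$ for almost every $b$. The map $\pi$ is proper on the support of $\chi_T$ and $\omega$ is closed, so $de_T=\pi_*(d\chi_T\wedge\omega)$ as distributions.

Since $d\chi_T$ is a multiple of $d\tau$, only the components $\omega(\partial_\vartheta,\partial_b)$ contribute. By semipositivity and the bound on the $b$-derivatives, these are $O(|\partial_\zeta u|)$. Cauchy–Schwarz gives
$$|de_T(b)|\le\frac{C}{T}\int_{T\le\tau\le2T}|\partial_\zeta u|\le C'\left(\frac1T\int_{T\le\tau\le2T}|\partial_\zeta u|^2\right)^{1/2}.$$
The right side is uniformly bounded. It tends to 0 for each $b$ because $e(b)$ is finite. Thus $de_T\to0$ in $L^1(U)$.

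By the Poincaré inequality, $e_T$ minus its mean tends to 0 in $L^1(U)$. So $e$ is almost everywhere constant on $U$. The claim follows since $\mathrm{Conf}_{m-1}$ is connected. ∎

**Claim 2.** *Every locally Lipschitz section $v$ over any fiber $C_b$ has energy at least $c$.*

*Proof of claim.* We may assume that $v$ has finite energy $E(v)$. We first show that $e(b)\le E(v)$.

The function $h=d(u,v)$ on $C_b$ satisfies $|dh|\le|du|+|dv|$, so $dh$ is square integrable. On each end this implies
$$\int_{T\le\tau\le2T}h^2=o(T^2).$$
Let $v_T$ equal $v$ away from $\{\tau\ge T\}$ and equal $u$ on $\{\tau\ge2T\}$. In between, interpolate along geodesics, linearly in $\tau$. There we have $|dv_T|\le|du|+|dv|+h/T$, so the energy of $v_T$ on the transition region tends to 0.

A harmonic map to a CAT(0) space minimizes energy among compactly supported variations [KS]. Comparing $u$ with $v_T$ and letting $T\to\infty$ gives $e(b)\le E(v)$.

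For $b'$ near $b$, there is a diffeomorphism $C_{b'}\to C_b$ that respects the flat bundle and whose dilatation tends to 1 as $b'\to b$. Pulling back $v$ and applying the previous paragraph at $b'$ gives $e(b')\le(1+o(1))E(v)$. By Claim 1 we can choose $b'\to b$ with $e(b')=c$. ∎

**Claim 3.** *There are fibers carrying sections of arbitrarily small energy.*

*Proof of claim.* For $T>3$, let $b_T=(0,e^T,e^{2T},\dots,e^{(m-2)T})$. In the coordinate $w=\log z$, the surface $\mathbb C\setminus b_T$ is the cylinder $\mathbb C/2\pi\sqrt{-1}\,\mathbb Z$ punctured at $T,2T,\dots,(m-2)T$.

Cut it along the circles $\operatorname{Re}w=lT\pm1$ and along small circles around these punctures. Conformally, the pieces are of three kinds:

- compact pairs of pants, which do not depend on $T$;
- *necks*, which are flat cylinders of length $T-2$;
- *cusps*, which are half-infinite flat cylinders.

This decomposition lifts to $C_{b_T}$. As $T$ varies, only the lengths of the necks change. The flat bundle on the pieces and its gluing maps stay the same. All constants below are independent of $T$.

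Let $Q\subset C_{b_T}$ be a component of the preimage of a pair of pants. Up to conjugation in $\mathrm{PB}_m$, a loop in $Q$ is a braid in which $z_i$ moves inside an annulus $|\operatorname{Re}w-lT|\le1$. This annulus contains just one other marked point. So $\pi_1(Q)$ consists of annular braids, and its image under $\sigma$ consists of neutral matrices.

By Lemma 2.1 there is a Lipschitz path $y_Q(s)$ in $Y$ that each element of $\pi_1(Q)$ displaces by $O(e^{-s})$. In the nonarchimedean case we take a constant path at a fixed point.

Choose a Lipschitz homotopy equivalence from $Q$ to a rose. Map the universal cover of the rose equivariantly to $Y$, sending a vertex to $y_Q(s)$ and edges to geodesics. This gives sections $f_{Q,s}$ over $Q$. By convexity of the metric on $Y$,
$$\mathrm{Lip}(f_{Q,s})\le Ce^{-s}\qquad\text{and}\qquad d(f_{Q,s},f_{Q,s'})\le C|s-s'|.$$
Extend $f_{Q,s}$ over the cylinders adjacent to $Q$ by making it independent of the axial coordinate. Now define a section $v$ over $C_{b_T}$ as follows.

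- On $Q$, set $v=f_{Q,\log T}$. Then $|dv|=O(1/T)$.
- On a cusp attached to $Q$, at distance $\tau$ from $Q$, set $v=f_{Q,\log(T+\tau)}$. Then $|dv|=O(1/(T+\tau))$.
- On a neck joining $Q$ to $Q'$, interpolate along geodesics from $f_{Q,\log T}$ to $f_{Q',\log T}$, linearly in the axial coordinate. These two sections are at distance $O(\log T)$, so $|dv|=O(\log T/T)$.

The total energy is $O((\log T)^2/T)$, which tends to 0. ∎

Claims 2 and 3 give $c=0$. So $u$ is locally constant on almost every fiber of $\pi$, and by continuity on every fiber. This holds for each $i$, and $z_1,\dots,z_m$ are local coordinates on $S$. Hence $u$ is constant. ∎

## 4 Mapping class groups

### 4.1 Passing to branched covers

*Proof of Theorem A.* Neutrality can be checked on powers, so we may shrink $\Gamma$. We can therefore assume that it is the fundamental group of a smooth variety $\mathcal M$ that is a finite cover of the moduli stack $\mathcal M_{g,n}$.

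Set $d=2g+3$, $r=2d+2g-2$ and $m=r+n$. Let $\mathcal H$ be the Hurwitz space parametrizing the following data:

- a configuration $z\in\mathrm{Conf}_m$;
- a connected degree $d$ cover $f\colon C\to\mathbb P^1$ with a single simple ramification point over each of $z_1,\dots,z_r$ and no other ramification;
- a marked point of $C$ over each of $z_{r+1},\dots,z_m$.

Since $d\ge3$, these data have no automorphisms. So $\mathcal H$ is a finite cover of $\mathrm{Conf}_m$ and carries an algebraic family of pointed genus $g$ curves [Ful]. Every pointed curve occurs: embed it by a line bundle of degree $d$ and take a general projection to $\mathbb P^1$.

It follows that some component $S$ of $\mathcal H\times_{\mathcal M_{g,n}}\mathcal M$ dominates $\mathcal M$. Its fundamental group is a finite-index subgroup $\Lambda\subset\mathrm{PB}_m$. The induced homomorphism $L\colon\Lambda\to\Gamma$ takes a braid to its lift to $C$. A dominant morphism of smooth varieties induces a map of fundamental groups with finite-index image [Kol, Proposition 2.10]. So it suffices to show that $\rho\circ L$ is neutral. By Theorem 3.1, we need only check this on annular braids.

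Let $\beta\in\Lambda$ be supported on an annulus $A$ containing at most two marked points. Over the complement of $A$, the lift of $\beta$ is a deck transformation of a finite cover. So some power of the lift is the identity outside $f^{-1}(A)$. This power is a product of commuting mapping classes, each supported on one component $Z$ of $f^{-1}(A)$.

Each marked point in $A$ accounts for exactly one ramification point or one marked point of $C$. Since $\chi(A)=0$, the Riemann–Hurwitz formula gives
$$\chi(Z\setminus\{\text{marked points}\})=-\#\{\text{ramification points in }Z\}-\#\{\text{marked points in }Z\}\ge-2.$$
Thus each $Z$ is small. After taking a further power, all the commuting factors lie in $\Gamma$ and have neutral images. Hence $\rho(L(\beta))$ is neutral. ∎

### 4.2 Varying the local field

*Proof of Corollary B.* (1) The image is defined over a finitely generated field. Suppose that some element has an eigenvalue $\lambda$ that is not a root of unity. By [Ti, Lemma 4.1], a finitely generated field containing $\lambda$ and the matrix entries embeds in a local field with $|\lambda|\ne1$. This contradicts Theorem A.

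So all eigenvalues are roots of unity. They have bounded degree over a finitely generated field, so only finitely many occur. By the trace argument in Lemma 2.1, every absolutely irreducible composition factor has finite image. Thus the image is virtually unipotent. In positive characteristic it is then finite, being finitely generated.

In characteristic 0, suppose that the image is infinite. Then some finite-index subgroup $\Gamma'\subset\Gamma$ has a surjection $\varphi\colon\Gamma'\to\mathbb Z$ that factors through $\rho$. It vanishes on small elements, since their images are torsion. The character $\gamma\mapsto2^{\varphi(\gamma)}$ contradicts Theorem A.

(2) By Theorem A and Lemma 2.1(1), each irreducible summand is bounded.

(3) Fix a finite place and a small element $\gamma$. The traces of all positive and negative powers of $\rho(\gamma)$ are bounded at this place, so $\rho(\gamma)$ is neutral there. By Theorem A, all eigenvalues of all elements are units at every finite place.

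(4) We may assume that the curve is smooth and affine. Suppose that some trace $t$ is nonconstant. Spread the curve, a point on it, and the family out over a finitely generated ring $R\subset\mathbb C$. By Newton's identities, the characteristic polynomial of each small element is constant along the curve. Evaluating at the chosen point shows that its coefficients lie in $R$.

Choose a maximal ideal of $R$ over which the curve is smooth and geometrically irreducible and $t$ remains nonconstant. The residue field is finite. Complete the function field of the reduced curve at a pole of $t$. Over this local field all small elements are neutral, while $|t|>1$. This contradicts Theorem A. ∎

## 5 The Torelli group

For a nilpotent endomorphism $N$, let $W(N)$ be its weight filtration. It is preserved by every automorphism that commutes with $N$.

We use the following results of Mochizuki [Mo]. The first is the semisimplicity of graded nearby cycles, applied to the blow-up of a stratum. The second is a special case of the compatibility of weight filtrations, which for variations of Hodge structure is due to Cattani–Kaplan [CK].

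**Theorem 5.1 (Mochizuki).** *Let $V$ be a semisimple complex local system on the complement of a normal crossings divisor in a smooth projective variety. Consider branches $D_j$ ($j\in J$) of the divisor through a point, with unipotent monodromies $\exp(N_j)$. For nonempty $I\subset J$, set $N_I=\sum_{j\in I}N_j$.*

1. *The fundamental group of a punctured neighborhood of the open stratum determined by $I$ acts semisimply on $\mathrm{Gr}^{W(N_I)}V$.*
2. *If $N_j$ acts as 0 on $\mathrm{Gr}^{W(N_I)}V$ for all $j\in J\setminus I$, then $W(N_J)=W(N_I)$.*

*Proof of Theorem C.* Passing to composition factors, assume that the representation $V$ is irreducible. We will show that $\mathcal I_g$ acts trivially.

Choose a finite cover of $\mathcal M_g$ whose Deligne–Mumford compactification is smooth with normal crossings boundary [Lo]. On this cover $V$ is a semisimple local system. Consider a boundary point at which exactly the curves $\gamma_1,\dots,\gamma_{g-1}$ are pinched. The local monodromies there are positive powers of the Dehn twists about the $\gamma_j$.

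The twist about $\gamma_j$ lies in $\mathcal I_g$ and is supported on $X_j$, so it acts unipotently. Let $N_j$ be the logarithm of the corresponding local monodromy, and set
$$W=W\Big(\sum_jN_j\Big),\qquad W^i=W\Big(\sum_{j\ne i}N_j\Big).$$

Let $G_i$ be the group of mapping classes that preserve each $\gamma_j$ with $j\neq i$ and each of its sides. It contains all mapping classes supported on $X_i$, and it preserves $W^i$. By Theorem 5.1(1), a finite-index subgroup of $G_i$ acts semisimply on $\mathrm{Gr}^{W^i}V$. Hence so does $G_i$.

Let $U_i\subset\mathcal I_g$ be the subgroup of elements supported on $X_i$. It is normal in $G_i$ and acts unipotently. By Kolchin's theorem, it fixes a nonzero vector in each irreducible $G_i$-summand of $\mathrm{Gr}^{W^i}V$. By normality it fixes the whole summand. Therefore
$$U_i\text{ acts trivially on }\mathrm{Gr}^{W^i}V.\tag{5.1}$$

In particular, $N_i$ acts as 0 there. Theorem 5.1(2) gives $W=W^i$, so $W$ is preserved by all mapping classes supported on $X_i$. This holds for every $i$, and the Lickorish generators [Li] of $\mathrm{Mod}_g$ can be chosen so that each is supported on some $X_i$. Thus $W$ is invariant under $\mathrm{Mod}_g$.

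Since $V$ is irreducible, $W=W^1$ has only one nonzero graded piece. By (5.1), the group $U_1$ acts trivially on $V$. The subsurface $X_1$ has genus 2 and one boundary component, so $U_1$ contains a genus 1 bounding pair map. For $g\ge3$ such a map normally generates $\mathcal I_g$ in $\mathrm{Mod}_g$ [Jo]. Hence $\mathcal I_g$ acts trivially. ∎

## 6 Automorphisms of free groups

Let $S_k$ be the set of the $4k(k-1)$ Nielsen automorphisms $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$ of $F_k$. They generate the index 2 subgroup $\mathrm{SAut}(F_k)$. We need the following quantitative form of property (T).

**Theorem 6.1 (Kaluba–Kielak–Nowak [KKN]).** *There are constants $\lambda_k$, growing linearly in $k$, with the following property. If $v$ is a vector in an orthogonal representation of $\mathrm{SAut}(F_k)$ that is perpendicular to the invariant vectors, then*
$$\sum_{s\in S_k}|sv-v|^2\ge\lambda_k|v|^2 .$$

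*Proof of Theorem D.* Fix $k\ge5$ with $\lambda_k\ge129$. Induce the action from $\Gamma$ to $\mathrm{Aut}(F_n)$. The induced action is on a finite power $X$ of the original manifold, which is again a Hadamard manifold. By hypothesis $\mathrm{Aut}(F_k)$ has bounded orbits on $X$, so it and its conjugates have fixed points. It is enough to find a point of $X$ fixed by $\mathrm{SAut}(F_n)$.

For $T\subset\{1,\dots,n\}$, let $S_T\subset S_n$ consist of the generators whose two indices lie in $T$. Set
$$E_T(x)=\sum_{s\in S_T}d(x,sx)^2 .$$
This is a smooth convex function with
$$\nabla E_T(x)=-4\sum_{s\in S_T}\log_x(sx).$$
Let $E=E_{\{1,\dots,n\}}$. Below, $e$ and $f$ denote 2-element subsets, so $E_T=\sum_{e\subset T}E_e$. Since $|S_e|=8$, Cauchy–Schwarz gives
$$|\nabla E_e|^2\le128\,E_e.\tag{6.1}$$

**Claim 1.** *If $e\cap f=\varnothing$, then $\langle\nabla E_e,\nabla E_f\rangle\ge0$.*

*Proof of claim.* Each $s\in S_f$ commutes with $S_e$, so $E_e(sx)=E_e(x)$. Convexity gives $\langle\nabla E_e(x),\log_x(sx)\rangle\le0$. Now sum over $s$. ∎

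**Claim 2.** *If $|T|=k$, then $|\nabla E_T|^2\ge\lambda_kE_T$.*

*Proof of claim.* Let $p$ be the point nearest to $x$ among those fixed by $S_T$, and let $v=\log_px$. The group generated by $S_T$ is a copy of $\mathrm{SAut}(F_k)$. It acts orthogonally on $T_pX$, and $v$ is perpendicular to the invariant vectors.

The map $\log_p$ is equivariant and does not increase distances, so Theorem 6.1 gives $E_T(x)\ge\lambda_k|v|^2$. Since $E_T(p)=0$, convexity gives $E_T(x)\le|\nabla E_T(x)|\,|v|$. Combining these two inequalities proves the claim. ∎

Write $|\nabla E|^2=A+B+C$. Here $A$, $B$ and $C$ are the sums of $\langle\nabla E_e,\nabla E_f\rangle$ over the ordered pairs with $|e\cap f|$ equal to 2, 1 and 0, respectively. Summing Claim 2 over all $T$ of size $k$ gives
$$\binom{n-2}{k-2}A+\binom{n-3}{k-3}B+\binom{n-4}{k-4}C\ \ge\ \lambda_k\binom{n-2}{k-2}E .$$
Dividing by $\binom{n-3}{k-3}$, we get
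$$B+\frac{k-3}{n-3}\,C\ \ge\ \frac{n-2}{k-2}\,(\lambda_kE-A).$$
We have $0\le A\le128E$ by (6.1), and $C\ge0$ by Claim 1. Therefore
$$|\nabla E|^2\ge B+C\ge(\lambda_k-128)E\ge E .$$

Along a trajectory of $\dot x=-\nabla E$, the function $E$ thus decays exponentially. Moreover $\frac{d}{dt}\sqrt E\le-\frac12|\dot x|$ as long as $E>0$, so the trajectory has finite length. Since $X$ is complete, it converges to a point with $E=0$. This point is fixed by $\mathrm{SAut}(F_n)$. ∎
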